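\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\def\bC{\mathbb{C}}
\def\bK{\mathbb{K}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\sA{\mathsf{A}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\ind{\mathrm{ind}}
\def\Perf{\mathrm{Perf}}
\def\Rep{\mathrm{Rep}}
\def\Sg{\mathrm{Sg}}
\def\Spec{\mathrm{Spec}\,}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\re{\mathrm{Re}\,}

\begin{document}

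\title{Surjectivity of the reduction modulo $\ell$\\ for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of residual characteristic $p$, and let $\ell\neq p$ be a prime. We prove that if $\ell$ does not divide the order of the relative Weyl group, then every irreducible $\overline{\mathbb F}_\ell$-representation of $G$ is a linear combination, with integer coefficients, of reductions of $\ell$-adic representations. For an arbitrary $\ell\neq p$, we prove that the cokernel of the reduction map is an $\ell$-group. There is no condition on $p$ or on the depth, and $\ell$ need not be banal. The main step is an analogue, in $K(1)$-local $K$-theory, of Brauer's theorem on the Cartan matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field $F$, whose residue field has $q$ elements and characteristic $p$. Fix a prime $\ell\neq p$ and put $k=\overline{\mathbb F}_\ell$. Denote by $R_k(G)$ the Grothendieck group of smooth $k$-representations of finite length, and by $R^{\rm int}(G)$ that of the $\Ql$-representations of finite length which are \textbf{integral}, that is, which contain an admissible stable lattice. By the Brauer--Nesbitt principle \cite[II.5.11]{V1}, reducing a lattice defines the \textbf{decomposition map}
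$$d_G:R^{\rm int}(G)\longrightarrow R_k(G).$$

The modular theory of a finite group rests on two theorems of Brauer \cite[Theorems 33 and 35]{Se}:
\begin{itemize}
\item the decomposition map is surjective;
\item the Cartan map, which sends a projective $k$-representation to the sum of its composition factors, has a finite $\ell$-group as cokernel.
\end{itemize}
The first one says that $R_k$ can be computed from characteristic zero, although an irreducible $k$-representation need not lift. This article is about the analogues of these theorems for $G$.

For $\GL_n(F)$ and its inner forms, $d_G$ is surjective. This is a consequence of the classification of irreducible $k$-representations by multisegments \cite{V2,D4,MS}. For classical groups and banal $\ell$, Droschl \cite{Dr} shows that every irreducible $k$-representation lifts. For other groups and non-banal $\ell$ no such classification is available, and the features of $\GL_n(F)$ on which it relies disappear. Supercuspidal support is not unique for $\mathrm{Sp}_8(F)$ \cite{D5}. For $\SL_2(F)$, Cui \cite{C} exhibits an irreducible supercuspidal $\ell$-adic representation whose reduction has two supercuspidal factors which are not inertially equivalent, and deduces that blocks are not indexed by inertial supercuspidal classes. That work, like Helm's for $\GL_n(F)$ \cite{He}, studies blocks by lifting projective covers of types to characteristic zero. We compare projective objects in the two characteristics for an arbitrary $G$, without types.

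\subsection{Main results}
Let $W$ be the relative Weyl group of $G$.

\begin{thm}[Theorem \ref{thm surj}]
\label{thm A}
If $\ell$ does not divide $|W|$, then $d_G$ is surjective.
\end{thm}

Thus every irreducible $k$-representation is a $\bZ$-linear combination of reductions of irreducible integral $\Ql$-representations. The excluded primes depend only on the relative root system, and not on $q$. The field $F$ may have either characteristic, and $G$ may be wildly ramified. Most of the work goes into the following statement, which holds for all $\ell\neq p$.

\begin{thm}[Theorem \ref{thm lgroup}]
\label{thm B}
Every element of the cokernel of $d_G$ is killed by a power of $\ell$.
\end{thm}

We do not determine this $\ell$-group when $\ell$ divides $|W|$.

Theorem \ref{thm B} is deduced from an analogue of Brauer's second theorem. There are too few projective representations of finite length, so we replace them by complexes. Let $D_{\rm fl}$ be the bounded derived category of $k$-representations of finite length, and let $\Perf_{\rm fl}$ be the subcategory of complexes having a finite projective resolution in $\Rep_k(G)$.

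\begin{thm}[Theorem \ref{thm cartan}]
\label{thm C}
For every prime $t\neq\ell$, the map of $K$-theory spectra $\bK(\Perf_{\rm fl})\to\bK(D_{\rm fl})$ becomes an equivalence after $K(1)$-localisation at $t$.
\end{thm}

\subsection{Structure of this paper}
Brauer's proofs use tensor products, and induction from small subgroups. Neither operation preserves admissibility. We argue instead on the spectrum of the integral Bernstein centre, which is possible thanks to the finiteness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}.

In Section \ref{sec prelim} we show that, at a non-closed point of this spectrum and after a Galois extension, the representations of $G$ are those of proper Levi subgroups. This adapts ideas from Dat's $\nu$-tempered representations \cite{D2}. In Section \ref{sec cartan} we prove Theorem \ref{thm C}. The degree of the Galois extension may be divisible by $t$, and this is the reason for the $K(1)$-localisation: it restores Galois descent \cite{T1,CMNN}. By induction the defect of the Cartan map is then concentrated at closed points, and a global computation on the building shows that it vanishes. This way of treating isolated points is borrowed from Deligne \cite{De}.

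Section \ref{sec zero} takes place in characteristic zero. We show that, over the set of points of the Bernstein variety with a given reduction modulo $\ell$, a virtual projective object whose multiplicities are all divisible by $t$ is itself divisible by $t$. We use a form of the asymptotic Hecke algebra of Braverman and Kazhdan \cite{BK}. Section \ref{sec dec} combines the two results to obtain Theorem \ref{thm B}. It then treats the remaining prime $\ell$ with an operator of Bernstein, Deligne and Kazhdan \cite{BDK}.

\section{Preliminary}
\label{sec prelim}

\subsection{Notations}
Fix a minimal parabolic subgroup of $G$ with Levi factor $M_0$. All Levi subgroups contain $M_0$. Fix an isomorphism $\Ql\cong\bC$, which determines $\sqrt q$.
\begin{itemize}
\item $K$: a finite extension of $\bQ_\ell^{\rm nr}(\sqrt q)$ in $\Ql$, which we may enlarge. Its ring of integers $\cO$ is henselian, with uniformiser $\varpi$ and residue field $k$.
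\item $i_P$, $r_P$: normalised parabolic induction and restriction. We write $i_M$, $r_M$ when $P$ is standard with Levi factor $M$.
\item $W_M$: the Weyl group of $M$. $M^0$: the subgroup generated by the compact subgroups of $M$.
\item $\Lambda_M$: the lattice of values, at a fixed uniformiser of $F$, of the cocharacters of the split centre of $M$. We put $\Lambda=\Lambda_G$.
\item $\fa_M=\Hom(M/M^0,\bR)=\Hom(\Lambda_M,\bR)$. It is a subspace of $\fa=\fa_{M_0}$. We fix a $W$-invariant scalar product, so that restriction to $\Lambda_M$ is the orthogonal projection $\fa\to\fa_M$.
\item The \textbf{centraliser} of $\nu\in\fa$ is the largest Levi subgroup $M$ with $\nu\in\fa_M$. Its Weyl group is the stabiliser of $\nu$.
\end{itemize}

For a noetherian ring $\sA$, we write $K_0(\sA)$ and $G_0(\sA)$ for the Grothendieck groups of finitely generated projective modules and of all finitely generated modules. They coincide if $\sA$ has finite global dimension. If $\sA$ is an $\cO$-algebra, there is a specialisation map
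$$\mathrm{sp}:G_0(\sA[1/\ell])\to G_0(\sA/\varpi),$$
which sends $N[1/\ell]$ to $N/\varpi N$ for every finitely generated $\cO$-flat module $N$.

\subsection{Finiteness and resolutions}
Fix a bound on the depth. From now on, all representations of $G$ and of its Levi subgroups have depth at most this bound. This condition is preserved by $i_P$, $r_P$ and unramified twists. It defines a direct factor of $\Rep_{\cO}(G)$ with a finitely generated projective generator \cite[Appendice A]{D3}. For a small congruence subgroup $U$, the functor $V\mapsto V^U$ therefore identifies this factor with the category of modules over a direct factor $A_G$ of the Hecke algebra $\cO[U\backslash G/U]$. Let $Z_G$ be the centre of $A_G$. Define $A_M$ and $Z_M$ in the same way, and put $A=A_G$, $Z=Z_G$. Note that $\Lambda_M$ maps to $Z_M^\times$.

\begin{thm}[{\cite[Sections 1 and 4]{DHKM}}]
\label{thm finite}
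The $\cO$-algebra $Z$ is finitely generated, and $A$ is a finite $Z$-module. For each Levi subgroup $M$ there is a finite homomorphism $Z\to Z_M$ for which the functors $i_P$ and $r_P$ are $Z$-linear. These functors preserve finite generation, and $r_{\bar P}$ is right adjoint to $i_P$.
\end{thm}

For a commutative $Z$-algebra $B$ we put $A_B=A\otimes_ZB$, and we use the same subscript for other $Z$-algebras. The parabolic functors, their adjunctions and the geometric lemma all pass to modules over $A_B$ and $A_M\otimes_ZB$. The functors $i_P$ and $r_P$ also preserve integrality and commute with the decomposition maps.

Let $\cF$ run over representatives of the $G$-orbits of facets of the reduced building. Let $G_\cF$ be the stabiliser of $\cF$ and $\epsilon_\cF$ its orientation character.

\begin{thm}[{\cite[II.3.1]{SS}, \cite[Theorem 2.4]{MeSo}}]
\label{thm SS}
There are open normal pro-$p$ subgroups $U_\cF\subset G_\cF$ such that every $\cO$-representation $V$ of the given bounded depth has a finite resolution, functorial in $V$, whose term of degree $j$ is
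$$\bigoplus_{\dim\cF=j}\ind_{G_\cF}^G(V^{U_\cF}\otimes\epsilon_\cF).$$
\end{thm}

We always project these terms to our direct factor. The groups $G_\cF/\Lambda U_\cF$ are finite.

\subsection{Newton points}
Let $\Omega$ be an algebraically closed field which is an $\cO$-algebra, and let $\Omega_0$ be an algebraically closed subfield containing the image of $\cO$. Let $v:\Omega^\times\to\bR$ be a group homomorphism trivial on $\Omega_0^\times$. For an irreducible cuspidal $\Omega$-representation $\sigma$ of a Levi subgroup $L$, denote by $\omega_\sigma$ the character by which $\Lambda_L$ acts, and put $\nu(\sigma)=v\circ\omega_\sigma\in\fa_L$.

\begin{lem}
\label{lem cusp}
\begin{enumerate}
\item The character $\omega_\sigma$ has values in $\Omega_0$ if and only if $Z_L$ acts on $\sigma$ through $\Omega_0$.
\item If an irreducible cuspidal representation $\sigma'$ of $L'\supset L$ is a subquotient of a representation parabolically induced from $\sigma$, then $\nu(\sigma')=\nu(\sigma)$.
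\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\omega_\sigma$ has values in $\Omega_0$. The coefficients of $\sigma$ have compact support modulo $\Lambda_L$ \cite[II.2.7]{V1}. So the coefficients of a given level of all the conjugates of $\sigma$ under $\mathrm{Aut}(\Omega/\Omega_0)$ lie in one finite dimensional space, and these conjugates fall into finitely many isomorphism classes. Each scalar by which $Z_L$ acts has then finitely many conjugates, hence lies in $\Omega_0$. The converse is clear.

For the second part, twist by an unramified character of $L'$ so that $\omega_{\sigma'}=1$. Then $Z_{L'}$ acts through $\Omega_0$ on $\sigma'$, hence on $\sigma$. Since $Z_L$ is finite over $Z_{L'}$, it also acts through $\Omega_0$, and $\nu(\sigma)=0$.
\end{proof}

\begin{defn}
Let $\tau$ be an irreducible $\Omega$-representation of $M$, and write it as a subquotient of a representation induced from an irreducible cuspidal $\sigma$. The \textbf{Newton point} of $\tau$ is the $W_M$-orbit of $\nu(\sigma)$.
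\end{defn}

This is independent of $\sigma$. Indeed, fix a cuspidal composition factor $\sigma'$ of a Jacquet module of $\tau$. The geometric lemma and Lemma \ref{lem cusp} give $\nu(\sigma')\in W_M\nu(\sigma)$. For the same reason, passing to a composition factor of $i_P\tau$ or $r_P\tau$ does not change the Newton point, up to the Weyl group of the larger group. Applying $v$ to the central character of $\tau$ gives the projection of its Newton point to $\fa_M$.

\begin{lem}
\label{lem rankone}
Let $Q$ be a maximal proper parabolic subgroup of $G$ with Levi factor $L$, and suppose that $\nu(\sigma)\notin\fa_G$. Then $i_Q\sigma$ is irreducible and isomorphic to $i_{\bar Q}\sigma$.
\end{lem}

\begin{proof}
We may assume that $Q$ is standard and that $\omega_\sigma$ is trivial on $\Lambda$. By Lemma \ref{lem cusp}, $i_Q\sigma$ has no cuspidal subquotient. The sum of its proper standard Jacquet modules has length two. So if it is reducible, it has an irreducible subrepresentation $\pi$ whose only non-zero proper standard Jacquet module is $r_Q\pi=\sigma$.

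Let $\Lambda^+\subset\Lambda_{M_0}$ be the finitely generated monoid of elements which contract the minimal parabolic subgroup, and let $e_U$ be the idempotent of $U$. The elements $e_Uae_U$, $a\in\Lambda^+$, span a commutative algebra $C$. By the Cartan decomposition, the Hecke algebra is a finite sum of subspaces $hCh'$ \cite[II.2.13]{V1}. By Jacquet's lemma, a non-zero eigenvalue of $e_Uae_U$ on $\pi^U$ is an eigenvalue of $a$ on the unnormalised Jacquet module defined by $a$. Hence there is none unless $a\in\Lambda_L$, and then it is $\omega_\sigma(a)$ times a power of $\sqrt q$.

The group $\Lambda_L/\Lambda$ is infinite cyclic. Let $a_0\in\Lambda^+$ generate it. Since $\omega_\sigma(a_0)$ is transcendental over $\Omega_0$, it lies in the maximal ideal of some valuation ring $V\supset\Omega_0$ of $\Omega$. All the above eigenvalues lie in $V$. So the image of $A\otimes_{\cO}V$ in $\End(\pi^U)$ is a finite $V$-module, and $Z$ acts on $\pi$ through $V$. By finiteness, $Z_L$ acts on $\sigma$ through $V$. This contradicts $\omega_\sigma(a_0^{-1})\notin V$.

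Thus $i_Q\sigma$ and $i_{\bar Q}\sigma$ are irreducible. Finally $\sigma$ is a composition factor of $r_{\bar Q}i_Q\sigma$, and the other factor, if there is one, has a different central character. So $\sigma$ is a quotient, which gives a non-zero map $i_Q\sigma\to i_{\bar Q}\sigma$.
\end{proof}

Let $B$ be a noetherian local $Z$-algebra with residue field $\kappa$, and take $\Omega=\bar\kappa$. Denote by $\cC(M,B)$ the category of $A_M\otimes_ZB$-modules of finite length. It has finitely many simple objects. We say that $B$ is \textbf{split} if, for every $M$ and every simple object $\tau$ of $\cC(M,B)$, all composition factors of $\tau\otimes_\kappa\Omega$ are isomorphic. This holds after any sufficiently large finite separable extension of $\kappa$. When $B$ is split, each simple object has a Newton point. We denote by $\cC(M,B)_\nu$ the subcategory of objects all of whose composition factors have Newton point $W_M\nu$.

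\begin{prop}
\label{prop newton}
Suppose that $B$ is split.
\begin{enumerate}
\item Let $M$ be the centraliser of $\nu$, and $P$ any parabolic subgroup with Levi factor $M$. Then $i_P:\cC(M,B)_\nu\to\cC(G,B)_\nu$ is an equivalence.
\item The category $\cC(G,B)$ is the product of the $\cC(G,B)_\nu$, for $\nu\in\fa/W$.
\end{enumerate}
The same holds with $G$ replaced by a Levi subgroup.
\end{prop}

\begin{proof}
An object of $\cC(M,B)$ is the direct sum of its localisations at the maximal ideals of $B[\Lambda_M]$. As $B$ is split, each ideal which occurs lies under a unique character $\omega:\Lambda_M\to\Omega^\times$. Let $e_\nu$ be the exact functor which keeps the summands with $v\circ\omega=\nu$. We use the following remark:
\begin{equation}
\label{eq norm}
\text{if $\nu'\in\fa$ projects to $\nu\in\fa_M$ and $\|\nu'\|\le\|\nu\|$, then $\nu'=\nu$.}
\end{equation}
It shows that $e_\nu r_P$ sends $\cC(G,B)_\nu$ to $\cC(M,B)_\nu$. This functor is left adjoint to $i_P$. For $\tau\in\cC(M,B)_\nu$, the cell of $w\notin W_M$ contributes to $r_Pi_P\tau$ only Newton points in $W_Mw\nu$, which differ from $\nu$. Hence the counit $e_\nu r_Pi_P\tau\to\tau$ is an isomorphism. It follows that $e_\nu r_P$ kills the kernel and the cokernel of the unit. So it remains to see that $e_\nu r_P\pi\neq0$ for every irreducible $\Omega$-representation $\pi$ with Newton point $W\nu$.

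Embed $\pi$ in $i_Q\sigma$, where $\sigma$ is cuspidal on $L$. After conjugation $\nu(\sigma)=\nu$, so $L\subset M$. Let $Q'\subset P$ be the parabolic subgroup with $Q'\cap M=Q\cap M$. A minimal gallery from $Q$ to $Q'$ crosses only walls of roots outside $M$. Lemma \ref{lem rankone} applies in the Levi subgroup attached to each of these walls, so $i_Q\sigma\cong i_{Q'}\sigma=i_P(i_{Q\cap M}\sigma)$. Frobenius reciprocity gives $e_\nu r_P\pi\neq0$.

For the second part, let $\pi,\pi'$ be simple with distinct Newton points $W\nu$, $W\nu'$, and $\|\nu'\|\le\|\nu\|$. Write $\pi=i_P\tau$ as in the first part. By \eqref{eq norm}, $e_\nu r_P\pi'=e_\nu r_{\bar P}\pi'=0$. The two adjunctions give $\Ext^1(\pi',\pi)=\Ext^1(\pi,\pi')=0$. The proofs for a Levi subgroup are the same.
\end{proof}

\begin{cor}
\label{cor newton}
\begin{enumerate}
\item Suppose that $B$ is split, and that $\Omega_0$ contains the image of $\Lambda$ but not the image of $Z$. Then $\cC(G,B)$ is a finite product of categories, each of which is equivalent by parabolic induction to a direct factor of $\cC(M,B)$ for some $M\neq G$.
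\item For an irreducible $\Omega$-representation $\tau$ of $M$, the composition factors of $i_P\tau$ do not depend on the parabolic subgroup $P$ with Levi factor $M$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\sigma$ be in the cuspidal support of one of the finitely many simple $A_\Omega$-modules. By Lemma \ref{lem cusp}, $\omega_\sigma$ does not take its values in $\Omega_0$. Since $\Omega^\times/\Omega_0^\times$ is a $\bQ$-vector space, we can choose $v$ such that all these $\nu(\sigma)$ are non-zero. They are orthogonal to $\fa_G$, so their centralisers are proper, and Proposition \ref{prop newton} gives the first part.

For the second part, replace the pair $\Omega_0\subset\Omega$ by $\Omega\subset\Omega'$, where $\Omega'$ is an algebraic closure of the fraction field of $\Omega[M/M^0]$. Let $\chi$ be the universal unramified character, and choose $v$ such that $\nu=v\circ\chi$ has centraliser $M$. For two choices $P,P'$, the geometric lemma gives $e_\nu r_{P'}i_P(\tau\chi)\cong\tau\chi$, so $i_P(\tau\chi)\cong i_{P'}(\tau\chi)$. Each element of $A$ has therefore the same characteristic polynomial on the two families. Specialise at $\chi=1$ and apply the Brauer--Nesbitt theorem.
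\end{proof}

\section{The Cartan map}
\label{sec cartan}

In this section and the next, $t$ is a prime different from $\ell$. It may be equal to $p$.

\subsection{Singularity categories}
Derived categories are regarded as stable $\infty$-categories, and $\bK$ is non-connective $K$-theory. We call a spectrum \textbf{negligible} if its $K(1)$-localisation at $t$ is zero. Negligible spectra are closed under shifts, extensions, arbitrary direct sums and retracts. A spectrum whose homotopy groups are killed by a power of $\ell$ is negligible.

Let $B$ be a noetherian commutative ring of finite dimension, $\sA$ a finite $B$-algebra, and $Y\subset\Spec B$ a closed subset. Denote by $D_Y(\sA)$ the derived category of bounded complexes of finitely generated modules with cohomology supported on $Y$. Let $\Perf_Y(\sA)$ be the subcategory of perfect complexes and $\Sg_Y(\sA)$ the quotient. Then $\bK(\Sg_Y(\sA))$ is the cofibre of the Cartan map $\bK(\Perf_Y(\sA))\to\bK(D_Y(\sA))$. When $B$ is local, the subscript $\fm$ stands for its closed point. We use three facts.

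\begin{itemize}
\item[(K1)] For $B$ local, $\Sg_\fm(\sA)$ depends only on the abelian category $\cC$ of $\sA$-modules of finite length, and it decomposes as a product when $\cC$ does. Indeed $D_\fm(\sA)=D^b(\cC)$ by the Artin--Rees lemma, and $X$ is perfect if and only if $\Ext^j(X,S)=0$ for all simple $S$ and all large $j$. In particular we may replace $B$ by its henselisation.
\item[(K2)] The spectrum $\bK(\Sg_Y(\sA))$ has a finite increasing filtration whose $j$-th graded piece is the direct sum of the $\bK(\Sg_\fm(\sA_\eta))$, over the points $\eta\in Y$ whose closure has dimension $j$. This is the localisation theorem \cite{TT,Ne}, applied to $\Perf$ and to $D$.
\item[(K3)] Let $B\to B'$ be a finite Galois extension of local rings. If $\bK(\Sg_\fm(\sA\otimes_BB'))$ is negligible, so is $\bK(\Sg_\fm(\sA))$.
\end{itemize}

Fact (K3) follows from the generalisation of Thomason's descent theorem in \cite[Section 5]{CMNN}: for any additive invariant $E$ of $\Perf(B)$-linear categories, $L_{K(1)}E(\Perf(B))$ is the spectrum of homotopy fixed points of the Galois group on $L_{K(1)}E(\Perf(B'))$. We apply it to $E=\bK(\mathcal D\otimes_B-)$, for $\mathcal D=\Perf_\fm(\sA)$ and for $\mathcal D=D_\fm(\sA)$. In both cases $\mathcal D\otimes_B\Perf(B')$ is the corresponding category for $\sA\otimes_BB'$, because $B'$ is \'etale, so that every object over $B'$ is a direct summand of the base change of its restriction.

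\subsection{Vanishing at all points}
Put $\bar Z=Z/\varpi$. For a prime $\eta$ of $\bar Z$ and a finite separable extension $\kappa$ of its residue field $\kappa(\eta)$, let $B(\eta,\kappa)$ be the finite \'etale extension of the henselisation of $\bar Z_\eta$ with residue field $\kappa$. Only closed points are needed later, but the induction requires all of them.

\begin{prop}
\label{prop vanish}
For every $B=B(\eta,\kappa)$, the spectrum $\bK(\Sg_\fm(A_B))$ is negligible.
\end{prop}

\begin{proof}
We assume the result for the proper Levi subgroups of $G$. By (K3) we may replace $\kappa$ by a finite Galois extension. Let $\xi$ be the image of $\eta$ in $\Spec k[\Lambda]$.

\emph{Case 1: $\kappa(\eta)$ is transcendental over $\kappa(\xi)$.} We may assume that $B$ is split. Apply Corollary \ref{cor newton}, with $\Omega_0$ the algebraic closure of $\kappa(\xi)$. By (K1), our spectrum is a finite sum of retracts of the spectra attached to the categories $\cC(M,B)$ with $M\neq G$. Since $Z_M$ is finite over $Z$, the ring $Z_M\otimes_ZB$ is a finite product of rings $B(\eta',\kappa')$ for the group $M$. We conclude by induction.

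\emph{Case 2: $\kappa(\eta)$ is algebraic over $\kappa(\xi)$.} We may assume that $\kappa$ is generated by $\kappa(\eta)$ and a finite Galois extension $\kappa_1$ of $\kappa(\xi)$. Let $S$ be the finite \'etale extension of the henselisation of $k[\Lambda]_\xi$ with residue field $\kappa_1$. It is a regular local ring. Put $Z'=\bar Z\otimes_{k[\Lambda]}S$ and $A'=A_{Z'}$, and let $Y\subset\Spec Z'$ be the fibre over the closed point of $S$.

The henselisation of $Z'$ at any point of $Y$ has the form $B(\eta',\kappa')$. Our ring $B$ occurs at a closed point, and the non-closed points fall under Case 1. Let $\cC_0$ be the category of $A'$-modules of finite length over $S$, and let $\Sg_0$ be the quotient of $D^b(\cC_0)$ by the complexes which are perfect over $A'$. Then $\bK(\Sg_0)$ is the first step of the filtration (K2), and our spectrum is a direct summand of it. By Case 1, the map
$$\iota:\bK(\Sg_0)\longrightarrow\bK(\Sg_Y(A'))$$
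has negligible cofibre. We will show that $\iota$ is a finite signed sum of maps which factor through negligible spectra. Then $L_{K(1)}\iota$ is both zero and an equivalence, so $\bK(\Sg_0)$ is negligible.

Put $A_\cF=S\otimes_{k[\Lambda]}k[G_\cF/U_\cF]$, a finite free $S$-algebra. The exact functor $V\mapsto V^{U_\cF}\otimes\epsilon_\cF$ sends $\cC_0$ to $A_\cF$-modules of finite length. By Mackey's formula it sends projective $A'$-modules to projective $A_\cF$-modules. A bounded complex of projective modules with finitely generated cohomology is perfect, so we get a functor $\Sg_0\to\Sg_\fm(A_\cF)$. Compact induction is exact and preserves finitely generated projective modules, so it gives a functor $\Sg_\fm(A_\cF)\to\Sg_Y(A')$. By Theorem \ref{thm SS} and the additivity theorem, $\iota$ is the alternating sum over $\cF$ of the composite maps.

It remains to see that $\bK(\Sg_\fm(A_\cF))$ is negligible. Let $\Gamma$ be the finite group $G_\cF/\Lambda U_\cF$. The tensor product over $k$ makes each homotopy group of this spectrum a module over the ring $G_0(k[\Gamma])$. For an $A_\cF$-module $N$ of finite length, $k[\Gamma]\otimes_kN\cong A_\cF\otimes_SN$ is perfect, because $S$ is regular. So projective $k[\Gamma]$-modules act by zero. By Brauer's theorem on the Cartan map of $\Gamma$, some power of $\ell$ is a combination of classes of projective modules. This power kills all the homotopy groups.
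\end{proof}

\begin{thm}
\label{thm cartan}
The map $L_{K(1)}\bK(\Perf_{\rm fl})\to L_{K(1)}\bK(D_{\rm fl})$ is an equivalence.
\end{thm}

\begin{proof}
In bounded depth, the cofibre of the Cartan map is the direct sum, over the closed points of $\Spec\bar Z$, of the spectra of Proposition \ref{prop vanish}. Then sum over all depths.
\end{proof}

Homotopy theory enters the rest of the article only through the following consequence.

\begin{cor}
\label{cor lambda}
Let $B$ be the henselisation of $\bar Z$ at a closed point, and $N$ a simple $A_B$-module. There is a homomorphism $\lambda_N$, from the group $G_0$ of right $A_B$-modules to the $t$-adic integers $\bZ_t$, such that $\lambda_N(eA_B)=\dim_keN$ for every idempotent $e\in A_B$.
\end{cor}

\begin{proof}
By Proposition \ref{prop vanish}, the class of $N$ comes from an element $X\in\pi_0L_{K(1)}\bK(\Perf_\fm(A_B))$. A finitely generated right module $V$ defines an exact functor
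$$V\otimes^{\mathbf L}_{A_B}-:\Perf_\fm(A_B)\to\Perf(k).$$
Let $\lambda_N(V)$ be the image of $X$ in $\pi_0L_{K(1)}\bK(k)$, which is $\bZ_t$ by Quillen's computation \cite{Q}. This is additive in $V$ by the additivity theorem. For $V=eA_B$ the functor extends to $D_\fm(A_B)$, and it sends $N$ to $eN$.
\end{proof}

\section{Projective objects in characteristic zero}
\label{sec zero}

Fix a closed point $x$ of $\Spec\bar Z$. Let $Z^h$ be the henselisation of $Z$ at $x$, and put
$$T=Z^h[1/\ell].$$
The image of $Z^h$ in the residue field of a maximal ideal of $T$ has dimension one. It is therefore quasi-finite, hence finite, over the henselian ring $\cO$. So the maximal ideals of $T$ are the integral characters of $Z$ which reduce to $x$.

Let $\sA$ be a finite $Z[1/\ell]$-algebra of finite global dimension. Its base change to $T$, or to a completed local ring of $T$, again has finite global dimension. Indeed, over a local base the global dimension is the projective dimension of the quotient by the radical, and this is unchanged by a flat unramified local extension. For a finitely generated projective $\sA_T$-module $P$ and an $\sA_T$-module $N$ of finite dimension over $K$, we put $\langle P,N\rangle=\dim_K\Hom(P,N)$.

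\begin{defn}
We say that $\sA$ is \textbf{detected by points} if, for all sufficiently large $K$, there are finitely many finite dimensional $\sA_T$-modules $N_j$ such that the map
$$K_0(\sA_T)/t\to\prod_j\bZ/t\bZ,\qquad y\mapsto(\langle y,N_j\rangle)_j$$
is injective.
\end{defn}

The algebra $A[1/\ell]$ has finite global dimension by a theorem of Bernstein (see \cite[II.3]{SS}). The aim of this section is to prove that it is detected by points.

\subsection{The asymptotic algebra}
We first work over $\bC$. The algebra $J$ below is modelled on that of \cite{BK}, whose simple modules are also studied in \cite{Su}. We give a direct construction with the properties that we need.

Let $\delta$ be a unitary discrete series representation of a Levi subgroup $M$. In bounded depth there are finitely many pairs $(M,\delta)$ up to conjugation and unitary unramified twist, and we fix representatives. Let $\Psi$ be the torus of unramified characters of $M$, and put $\re\chi=\log|\chi|\in\fa_M$. Let $\Gamma$ be the finite group of pairs $(w,\psi)$, with $w\in N_G(M)/M$, $\psi\in\Psi$ and $w\delta\cong\delta\psi$. It acts on $\Psi$ by $\chi\mapsto\psi\cdot w\chi$. Each such $\psi$ is unitary, and $\Gamma_\chi$ is isomorphic to the stabiliser of $\delta\chi$ in $N_G(M)/M$.

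For $P$ with Levi factor $M$, let $I_P$ be the free $\bC[\Psi]$-module, with an action of $A$, whose fibres are the $i_P(\delta\chi)^U$. We recall three classical facts.
\begin{itemize}
\item[(H1)] If $P$ and $P'$ are adjacent along a root $\alpha$, there is a rational intertwining operator $I_P\to I_{P'}$ which is regular and invertible outside finitely many hypersurfaces. On each of these, $\langle\re\chi,\alpha^\vee\rangle$ is a non-zero constant. This is the rank one operator, normalised to be invertible for unitary $\chi$ \cite[IV]{Wa}.
\item[(H2)] For unitary $\chi$, the normalised operators give a projective action of $\Gamma_\chi$ on $i_P(\delta\chi)$. The subgroup $\Gamma'_\chi$ acting by scalars is generated by reflections. The operators indexed by $R=\Gamma_\chi/\Gamma'_\chi$ form a basis of $\End_G(i_P(\delta\chi))$ (\cite{Si}, \cite[Section 2]{Ar}).
\item[(H3)] An irreducible tempered representation is a summand of $i_P(\delta\chi)$, for a unitary pair $(M,\delta\chi)$ which is unique up to conjugation \cite[III.4.1]{Wa}. The irreducible representations are the Langlands quotients of the standard modules. In a standard module, the Langlands quotient occurs once, and the other factors have a Langlands exponent of strictly smaller norm \cite[XI.2]{BW}.
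\end{itemize}

By (H2) the map $A\otimes_{\cO}\bC(\Psi)\to\End(I_P\otimes\bC(\Psi))$ is surjective. Its kernel is independent of $P$ by (H1), hence stable under the action of $\Gamma$ on the second factor. So the quotient $E_{\rm gen}$ is a matrix algebra with a semilinear action of $\Gamma$.

Say that $P$ is \textbf{adapted} to $\chi$ if $\re\chi$ lies in the closed chamber of $P$. For such a $P$, let $E_\chi\subset E_{\rm gen}$ be the endomorphism algebra of the localisation of $I_P$ at $\chi$. Two adapted subgroups are joined by a gallery whose walls contain $\re\chi$, so $E_\chi$ is well defined by (H1).

These algebras glue. Let $P$ be adapted to $\chi_0$, and remove from $\Psi$ those hypersurfaces of (H1) which do not contain $\chi_0$. Let $\chi$ be in the remaining open set, with $P'$ adapted to $\chi$. A minimal gallery from $P$ to $P'$ crosses only roots with $\langle\re\chi_0,\alpha^\vee\rangle\ge0\ge\langle\re\chi,\alpha^\vee\rangle$. No hypersurface attached to such a root contains both $\chi_0$ and $\chi$, so none contains $\chi$. Hence $E_\chi$ can be computed with $P$ on the whole open set.

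We obtain a $\Gamma$-stable Azumaya algebra $E\subset E_{\rm gen}$ over $\bC[\Psi]$. It is generically split and $\Psi$ is smooth, so $E$ is the endomorphism algebra of a vector bundle. Put
$$J_\delta=E^\Gamma,\qquad J=\prod_\delta J_\delta,\qquad\phi:A\otimes_{\cO}\bC\to J,$$
where $\phi$ is given by the action of $A$. The algebra $J$ is finite over $Z\otimes_{\cO}\bC$. For a simple $J_\delta$-module $S$, let $a(S)$ be the norm of the real part of the central character of the cuspidal support of $\delta$.

\begin{prop}
\label{prop J}
\begin{enumerate}
\item The algebra $J$ has finite global dimension.
\item There is a bijection $S\mapsto L(S)$ from simple $J$-modules to simple $A\otimes_{\cO}\bC$-modules, such that $\phi^*S$ contains $L(S)$ once and its other composition factors are of the form $L(S')$ with $a(S')>a(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\chi=\chi_u|\chi|$ and an adapted $P$. Let $L$ be the centraliser of $\re\chi$ and put $Q=LP$. Let $I_L$ be the unitary representation of $L$ induced from $\delta\chi_u$. The fibre of $E$ at $\chi$ is $E(\chi)=\End(i_Q(I_L|\chi|)^U)$. The group $\Gamma_\chi$ fixes $\re\chi$, so it is the group attached by (H2) to $L$ and $\delta\chi_u$. The operators (H1) for the roots of $L$ are invertible at $\chi$. Therefore $\Gamma_\chi$ acts on $E(\chi)$ through conjugation by the normalised operators of $I_L$, induced to $G$. By (H2),
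$$E(\chi)^{\Gamma_\chi}=\prod_\tau\End(i_Q(\tau|\chi|)^U),$$
where $\tau$ runs over the classes of irreducible summands of $I_L$. This algebra is the quotient by its radical of the completion $\hat J$ of $J_\delta$ at the orbit of $\chi$. With (H3), we see that $\phi^*$ is a bijection from simple $J$-modules to standard modules. Let $L(S)$ be the Langlands quotient. The real part of its cuspidal support has squared norm $a(S)^2+\|\re\chi\|^2$. All factors of $\phi^*S$ have the same cuspidal support, so (H3) gives the second part.

For the first part we argue as in \cite{OS}. Let $\hat O$ be the completed local ring of $\Psi$ at $\chi$. The algebra sections of $E\otimes\hat O\to E(\chi)$ form a homogeneous space under a pro-unipotent group, so one of them is fixed by the finite group $\Gamma_\chi$. Since $\Gamma'_\chi$ acts trivially on $E(\chi)$, we get
$$\hat J\cong(E(\chi)\otimes_\bC O')^R,\qquad O'=\hat O^{\Gamma'_\chi}.$$
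The ring $O'$ is regular by Chevalley's theorem. Thus $(E(\chi)\otimes O')\rtimes R$ has finite global dimension, and $\hat J$ is its corner algebra for the averaging idempotent of $R$. By (H2), every irreducible projective representation of $R$ with the relevant cocycle occurs in $I_L$. This means that the idempotent kills no simple module of $E(\chi)\rtimes R$. So the two algebras are Morita equivalent.
\end{proof}

Enlarge $K$ so that the algebras $E$, the actions of the groups $\Gamma$ and the map $\phi$ are defined over $K$. From now on $J$ denotes the resulting finite $Z[1/\ell]$-algebra.

\begin{lem}
\label{lem field}
Let $\kappa$ be a field over $Z[1/\ell]$. Then $\phi^*:G_0(J_\kappa)\to G_0(A_\kappa)$ is bijective. The product of the numbers $\dim_\kappa\End(S)$, over the simple modules $S$, is the same for $J_\kappa$ and $A_\kappa$.
\end{lem}

\begin{proof}
All our data are defined over a finitely generated subfield of $K$, and any finitely generated extension of this subfield embeds in $\bC$ over it. So the second part of Proposition \ref{prop J} holds for $A_{\bar\kappa}\to J_{\bar\kappa}$. The bijection is determined by $\phi^*$, by descending induction on $a$, so it is Galois equivariant.

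Let $S$ be a simple $J_\kappa$-module, with $S\otimes\bar\kappa=\bigoplus_{i=1}^nS_i^{m}$. It corresponds to a simple $A_\kappa$-module $L$ with $L\otimes\bar\kappa=\bigoplus_{i=1}^nL(S_i)^{m'}$. Their endomorphism algebras have dimensions $nm^2$ and $nm'^2$. The multiplicity of $L$ in $\phi^*S$ is $m/m'$, so $m'$ divides $m$. Let $e\in A_\kappa$ be a primitive idempotent belonging to $L$. Then $\phi(e)S$ has dimension $nmm'$ over $\kappa$ and is a vector space over $\End(S)$, so $m$ divides $m'$. Hence $m=m'$, and the matrix of $\phi^*$ is unitriangular.
\end{proof}

\begin{prop}
\label{prop compare}
The maps $\phi^*:K_0(J_T)\to K_0(A_T)$ and $\phi_*=J\otimes^{\mathbf L}_A-:K_0(A_T)\to K_0(J_T)$ are both surjective.
\end{prop}

\begin{proof}
Over a noetherian base $B$, either map is surjective on $G_0$ as soon as, for every prime $\eta$, it is surjective on the Grothendieck groups of modules of finite length over $B_\eta$. Indeed, let $N$ be a module and $\eta$ a generic point of its support $Y$. Subtracting from $[N]$ the image of a class supported on $Y$, we make it vanish at $\eta$. What remains is a combination of modules with smaller support, and noetherian induction applies.

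By Lemma \ref{lem field}, $\phi^*$ is therefore surjective on $G_0$ over every noetherian $Z[1/\ell]$-algebra. The same holds for right modules, because the lemma is invariant under linear duality.

Let $B$ be a completed local ring of $T$, with residue field $\kappa$. The algebras $A_B$ and $J_B$ are semiperfect, have finite global dimension, and have the same number of simple modules. Their groups $G_0$ of right modules are thus free of the same rank, and $\phi^*$ is an isomorphism between them. Pair finitely generated right modules with left modules of finite length by
$$(V,N)=\sum_j(-1)^j\,\mathrm{length}_B\mathrm{Tor}_j(V,N).$$
In the bases of indecomposable projective and of simple modules, this pairing is diagonal with entries $\dim_\kappa\End(S)$. By Lemma \ref{lem field} it has the same determinant for the two algebras. Since $(\phi^*V,N)=(V,\phi_*N)$, the map $\phi_*$ has determinant $\pm1$ on modules of finite length. The first paragraph now applies to $\phi_*$ over $T$.
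\end{proof}

\subsection{Crossed products}
We call a variety over $Z[1/\ell]$ \textbf{toric} if it is a finite disjoint union of split $K$-tori $\Spec K[X]$, such that $Z$ maps into $\cO[X]$ and $\cO[X]$ is finite over $Z$. The ring $\cO[X]$ is then the integral closure of $Z$ in $K[X]$. So a toric variety has a smooth model over $\cO$ which is finite over $Z$ and stable under all $Z$-automorphisms.

In this subsection $\Psi$ is toric, $E$ is the endomorphism algebra of a vector bundle on $\Psi$, and a finite group acts on $E$ by $Z$-algebra automorphisms. The crossed product has finite global dimension.

\begin{lem}
\label{lem coprime}
If the group $H$ has order prime to $\ell$, then $E\rtimes H$ is detected by points.
\end{lem}

\begin{proof}
The base change to $Z^h$ of the smooth model is a finite product of henselian regular local rings $S$, with residue field $k$, in which $\varpi$ is prime. Up to Morita equivalence we may consider one of them, and replace $H$ by its stabiliser. The ring $S[1/\ell]$ has trivial Picard group. Our algebra is therefore Morita equivalent to a twisted crossed product $S[1/\ell]*_cH$, with $c\in H^2(H,S[1/\ell]^\times)$.

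The group $S[1/\ell]^\times/K^\times=(1+\fm_S)/(1+\varpi\cO)$ is uniquely divisible by $|H|$, so $c$ comes from $H^2(H,K^\times)$. After enlarging $K$, it is represented by a cocycle with values in the $|H|$-th roots of unity. Then $S*_cH$ is defined. It is semiperfect of finite global dimension, and $\cO_c[H]$ is a product of matrix algebras. Hence $G_0(S*_cH)$ has as basis the projective modules $S\otimes_\cO\rho$, where $\rho$ runs over the indecomposable projective $\cO_c[H]$-modules. Their localisations generate $G_0(S[1/\ell]*_cH)$.

The fixed subscheme of $H$ in the smooth model is smooth over $\cO$, since $|H|$ is invertible. So there is an $H$-invariant homomorphism of $\cO$-algebras $S\to\cO$. Through it, the spaces $\rho[1/\ell]$ become finite dimensional modules over $S[1/\ell]*_cH$. They are dual to the above generators for the pairing $\langle\ ,\ \rangle$.
\end{proof}

The next proof follows the concentration theorem of equivariant $K$-theory \cite{T2}.

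\begin{prop}
\label{prop crossed}
If $\Psi$ is connected, then $E\rtimes\Gamma$ is detected by points for every finite group $\Gamma$.
\end{prop}

\begin{proof}
Let $K$ contain the $|\Gamma|$-th roots of unity. For $\Gamma_1\subset\Gamma$, put $\mathcal K(\Gamma_1)=K_0((E\rtimes\Gamma_1)_T)/t$. These groups are modules over the character rings $R(\Gamma_1)[1/\ell]$, and they have induction and restriction maps satisfying the projection formula. Restriction is adjoint to the induction of finite dimensional modules.

By Brauer induction \cite[Theorem 18]{Se}, $\mathcal K(\Gamma)$ injects into the product of the $\mathcal K(\Gamma_1)$ with $\Gamma_1$ elementary for the prime $t$. So we may assume that $\Gamma=C\times H$, where $C$ is a cyclic $\ell$-group and $H$ has order prime to $\ell$.

For $D\subset C$, let $\varepsilon_D$ be the characteristic function of the set of generators of $D$. It is an idempotent of $R(D)[1/\ell]$. Indeed, if $D\neq1$ and $D'$ is its subgroup of index $\ell$, then $\varepsilon_D=1-\ell^{-1}\sum\theta$, the sum being over the characters $\theta$ of $D/D'$. We have
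$$1=\sum_{D\subset C}[C:D]^{-1}\Ind_D^C\varepsilon_D.$$
It therefore suffices to detect each group $\varepsilon_D\mathcal K(D\times H)$ by finitely many modules. For $D=1$ this is Lemma \ref{lem coprime}, so let $D\neq1$.

Let $j:Y\to\Psi$ be the inclusion of the fixed locus of $D$. A generator $d$ of $D$ acts by $\chi\mapsto\psi\cdot w\chi$, where $w$ is a group automorphism and $\psi$ is integral. The valuation of a fixed point is then fixed by $w$, so every component of $Y$ is a translate of a subtorus by an integral point. Thus $Y$ is toric for large $K$.

\emph{Step 1: the restriction $j^*$ is injective on $\varepsilon_D\mathcal K(D\times H)$.} Let $N$ be a module supported on the reduced closure of an orbit of primes outside $Y_T$. The inertia groups of these primes do not contain $D$, so they lie in $D'\times H$. By Hilbert's Theorem 90, $N\otimes\theta$ and $N$ are isomorphic at the generic points for each character $\theta$ of $D/D'$. Hence $\varepsilon_D[N]$ is a combination of modules with smaller support. Since $\varepsilon_D$ is idempotent, noetherian induction shows that $j_*$ is surjective on the parts cut out by $\varepsilon_D$.

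The cotangent bundle of a torus is equivariantly constant. The conormal bundle of $Y$ is thus given by a representation $\mathcal N$ of $D\times H$ without $D$-fixed vectors, and $j^*j_*$ is multiplication by $\sum(-1)^i\bigwedge^i\mathcal N$. On the support of $\varepsilon_D$, the values of this character are products of numbers $1-\zeta$, with $\zeta$ a root of unity of order divisible by $\ell$. These are units of $\overline\bZ[1/\ell]$. So the character is invertible in $\varepsilon_DR(D\times H)[1/\ell]$, which proves Step 1.

\emph{Step 2: $E|_Y\rtimes(D\times H)$ is detected by points.} The element $d$ acts on $E|_Y$ linearly over $K[Y]$. As $\mathrm{Pic}(Y)=0$, it acts through conjugation by a unit $u$, and $u^{|D|}\in K[Y]^\times$. The element $z=u^{-1}d$ is central in $E|_Y\rtimes D$, so
$$E|_Y\rtimes D=E|_Y\otimes_{K[Y]}K[Y'],\qquad K[Y']=K[Y][z]/(z^{|D|}-u^{-|D|}).$$
On each component of $Y$, the unit $u^{|D|}$ is a constant times a character. After enlarging $K$ and rescaling $z$, the components of $Y'$ are therefore tori isogenous to those of $Y$, and $Y'$ is toric. The group $H$ acts on $E|_Y\rtimes D$, and Lemma \ref{lem coprime} applies.

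Since $\langle j^*y,N\rangle=\langle y,j_*N\rangle$, the two steps finish the proof.
\end{proof}

\begin{thm}
\label{thm detect}
The algebra $A[1/\ell]$ is detected by points.
\end{thm}

\begin{proof}
We first treat $J_\delta=E^\Gamma$, and we may assume that $(J_\delta)_T\neq0$. By the description of the maximal ideals of $T$, there is $\chi_0\in\Psi$ such that $Z$ acts integrally on $\delta\chi_0$. Then so does $Z_M$, and for large $K$ the representation $\delta\chi_0$ has an admissible $\cO$-lattice. The twist of this lattice by $\cO[M/M^0]$ is stable under $Z_M$. So, taking $\chi_0$ as the origin of $\Psi$, the ring $Z_M$ maps into $\cO[M/M^0]$. The latter is finite over $\cO[\Lambda_M]$, hence over $Z_M$, hence over $Z$. Thus $\Psi$ is toric, and $\cB=E\rtimes\Gamma$ is detected by points.

We have $J_\delta=e\cB e$ for the averaging idempotent $e$. The map $K_0((J_\delta)_T)\to K_0(\cB_T)$ given by $\cB e\otimes-$ is split by $N\mapsto eN$, because $J_\delta$ has finite global dimension. These two functors are adjoint. So $J_\delta$, and hence $J$, is detected by points.

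In particular $K_0(J_T)/t$ is finite. By Proposition \ref{prop compare}, each of the groups $K_0(J_T)/t$ and $K_0(A_T)/t$ surjects onto the other. So $\phi_*$ is bijective modulo $t$. We conclude with the identity $\langle\phi_*y,N\rangle=\langle y,\phi^*N\rangle$.
\end{proof}

\section{The decomposition map}
\label{sec dec}

\subsection{The primes different from $\ell$}
Let $x$ be a closed point of $\Spec\bar Z$, and let $\pi_1,\dots,\pi_n$ be the irreducible $k$-representations on which $Z$ acts through $x$. They span a subgroup $R_x$ of $R_k(G)$. Every irreducible $k$-representation lies in such a subgroup, for a suitable bound on the depth.

\begin{thm}
\label{thm lgroup}
The image of $R_x$ in the cokernel of $d_G$ is a finite $\ell$-group.
\end{thm}

\begin{proof}
Put $A^h=A_{Z^h}$. Since $Z^h$ is henselian, there are idempotents $e_i\in A^h$ such that $\dim_ke_i\pi_j^U$ is $1$ for $i=j$ and $0$ otherwise. Let $N$ be a simple $A_T$-module. The image of $A^h$ in $\End_K(N)$ is finite over $\cO$. So $N$ defines an integral representation of finite length, and
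\begin{equation}
\label{eq reciprocity}
d_G(N)=\sum_i\dim_K(e_iN)\,\pi_i=\sum_i\langle A_Te_i,N\rangle\,\pi_i.
\end{equation}

The image of $R_x$ in the cokernel is finitely generated. If it is not a finite $\ell$-group, it surjects onto $\bZ/t\bZ$ for some prime $t\neq\ell$. Let $c_i\in\bZ$ lift the image of $\pi_i$. These integers are not all divisible by $t$. Take $K$ large enough for Theorem \ref{thm detect}, and put $y=\sum c_i[A_Te_i]$. By \eqref{eq reciprocity}, $\langle y,N\rangle$ is divisible by $t$ for every finite dimensional $N$. Hence $y\in tK_0(A_T)$.

Dualising projective modules, we see that $\sum c_i[e_iA_T]$ is divisible by $t$ in the group $G_0$ of right $A_T$-modules. Applying $\mathrm{sp}$, the class $\sum c_i[e_i(A^h/\varpi)]$ is divisible by $t$ in the group $G_0$ of right $A^h/\varpi$-modules. The homomorphism attached to $\pi_j$ by Corollary \ref{cor lambda} sends this class to $c_j$. So $c_j\in t\bZ_t$ for all $j$, a contradiction.
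\end{proof}

\subsection{The prime $\ell$}
For a proper standard Levi subgroup $M$, put $\Theta_M=i_Mr_M$ and $n_M=|N_G(M)/M|$. Let $s$ be the semisimple $F$-rank of $G$. Following \cite{BDK} (see also \cite{D1} for its use in $K$-theory), define
$$\Delta=\Delta_0\Delta_1\cdots\Delta_{s-1},\qquad\Delta_j=\prod_M(n_M-\Theta_M),$$
where $M$ runs, in a fixed order, over the standard Levi subgroups of semisimple rank $j$. This is a formal combination of exact $Z$-linear functors. It acts on the $K$-groups of the module categories below, compatibly with the localisation sequences. Its constant term $c=\prod_Mn_M$ divides a power of $|W|$.

\begin{lem}
\label{lem BDK}
Over an algebraically closed field, $\Delta$ kills the class of every representation induced from an irreducible representation of a proper Levi subgroup.
\end{lem}

\begin{proof}
Let $F_j$ be the span of the classes induced from Levi subgroups of semisimple rank at most $j$, and let $L$ be standard of semisimple rank $j$. For $M$ of the same rank, the geometric lemma and the second part of Corollary \ref{cor newton} show that, modulo $F_{j-1}$, the class $\Theta_Mi_L\tau$ is $n_Mi_L\tau$ if $M$ is conjugate to $L$, and zero otherwise. Each $\Theta_M$ preserves $F_{j-1}$. Hence $\Delta_jF_j\subset F_{j-1}$, and $\Delta F_{s-1}=0$.
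\end{proof}

Let $\omega:\Lambda\to\cO^\times$ be a character, and put $A_\omega=A\otimes_{\cO[\Lambda],\omega}\cO$. For $C=K$ or $k$, let $\mathcal Q_C$ be the quotient of the category of finitely generated $A_\omega\otimes_\cO C$-modules by the modules of finite length.

\begin{lem}
\label{lem nilpotent}
Some power of $\Delta$ is zero on $K_0(\mathcal Q_C)$ and on $K_1(\mathcal Q_C)\otimes\bQ$.
\end{lem}

\begin{proof}
Filter $\mathcal Q_C$ by the dimension of supports. By localisation and d\'evissage, it is enough to show that $\Delta$ is zero on $G_0(A_\kappa)$ and on $G_1(A_\kappa)\otimes\bQ$, where $\kappa$ is the residue field of a non-closed point of $\Spec(Z\otimes_{\cO[\Lambda],\omega}C)$. Apply the first part of Corollary \ref{cor newton}, with $B=\bar\kappa$ and $\Omega_0=\bar C$. It shows that every simple $A_{\bar\kappa}$-module is properly induced. By Lemma \ref{lem BDK}, $\Delta$ is zero on $G_0(A_{\bar\kappa})$, hence on $G_j(A_{\bar\kappa})=G_0(A_{\bar\kappa})\otimes K_j(\bar\kappa)$. By the transfer, the map $G_j(A_\kappa)\to G_j(A_{\bar\kappa})$ has torsion kernel, and $G_0(A_\kappa)$ has no torsion.
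\end{proof}

\begin{thm}
\label{thm surj}
If $\ell$ does not divide $|W|$, then $d_G$ is surjective.
\end{thm}

\begin{proof}
By induction, the image of $d_G$ contains all properly induced classes. Let $\pi$ be an irreducible $k$-representation, and let $\omega$ be the Teichm\"uller lift of the character by which $\Lambda$ acts. Let $\Delta^m$ be a power as in Lemma \ref{lem nilpotent}, for both $K$ and $k$.

Each $\pi^{U_\cF}\otimes\epsilon_\cF$ is a representation of the finite group $G_\cF/U_\cF\ker\omega$, in which $\Lambda/\ker\omega$ is central of order prime to $\ell$. By Brauer's theorem, for large $K$ it is the reduction of a virtual $K$-representation on which $\Lambda$ acts by $\omega$. Inducing these to $G$ and using Theorem \ref{thm SS}, we find $y\in G_0(A_\omega\otimes K)$ with $\mathrm{sp}(y)=[\pi]$ in $G_0(A_\omega\otimes k)$.

By Lemma \ref{lem nilpotent}, $\Delta^my$ is a combination of simple modules $N$. If $Z$ acts integrally on $N$, then $N$ is integral and $\mathrm{sp}(N)$ is the class of $d_G(N)$. Otherwise $\varpi$ is invertible in the image of $Z$ in $\End(N)$, and $\mathrm{sp}(N)=0$. Since $\mathrm{sp}$ commutes with $\Delta$, there is $z\in R^{\rm int}(G)$ such that
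$$u=\Delta^m\pi-d_G(z)\in R_k(G)$$
has zero image in $G_0(A_\omega\otimes k)$. Thus $u$ is the boundary of an element of $K_1(\mathcal Q_k)$. By Lemma \ref{lem nilpotent}, $\Delta^mu$ is a torsion element of $R_k(G)$, hence zero. We obtain $\Delta^{2m}\pi=d_G(\Delta^mz)$.

Now $\Delta^{2m}\pi-c^{2m}\pi$ is a combination of properly induced classes. So the image of $\pi$ in the cokernel of $d_G$ is killed by $c^{2m}$, which is prime to $\ell$. By Theorem \ref{thm lgroup} it is also killed by a power of $\ell$, so it is zero.
\end{proof}

\subsection{Consequences}
The modules $A^he_i$ are the projective covers of the $\pi_i$ over $Z^h$. By \eqref{eq reciprocity}, the map which sends a projective module $P$ to the function $N\mapsto\langle P[1/\ell],N\rangle$ on integral irreducible $\Ql$-representations is the transpose of $d_G$. We call this function the \textbf{character} of $P$. Theorems \ref{thm lgroup} and \ref{thm surj} give, by transposition, the remaining side of Brauer's triangle.

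\begin{cor}
For every $\ell\neq p$, two finitely generated projective $A^h$-modules with the same character are isomorphic. If $\ell$ does not divide $|W|$, the character map identifies $K_0(A^h)$ with a direct summand of the group of all integer-valued functions.
\end{cor}

Let $H$ be a compact open subgroup of pro-order prime to $\ell$, for instance a pro-$p$ subgroup. Its irreducible representations over $k$ and over $\Ql$ correspond, and their multiplicities are preserved by reduction.

\begin{cor}
Suppose that $\ell$ does not divide $|W|$. For every irreducible $k$-representation $\pi$ there are complex representations $\Pi^+$, $\Pi^-$ of finite length such that $\pi|_H=\Pi^+|_H-\Pi^-|_H$ for all such $H$ simultaneously.
\end{cor}

So every linear relation, and every linear congruence, which holds among these multiplicities for all complex representations of finite length holds modulo $\ell$ as well. Local character expansions modulo $\ell$ were obtained directly by Tsai \cite{Ts}.

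\begin{ex}
For any $F$ and $\ell\neq p$, the map $d_G$ is surjective in the following cases:
\begin{itemize}
\item $G$ has semisimple $F$-rank one and $\ell$ is odd. This includes the example $G=\SL_2(\bQ_5)$, $\ell=3$ of \cite{C}.
\item $G=\SL_m(D)$, for a central division algebra $D$ of any degree, and $\ell>m$.
\item $G=\mathrm{Sp}_{2n}(F)$ and $\ell>\max(n,2)$. This includes $\mathrm{Sp}_8(F)$ with $\ell$ an odd divisor of $q^2+1$, where supercuspidal support is not unique.
\item $G$ is of exceptional type and $\ell\ge11$.
\end{itemize}
\end{ex}

\begin{thebibliography}{DHKM}

\bibitem[Ar]{Ar} J.~Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).

\bibitem[BDK]{BDK} J.~Bernstein, P.~Deligne, D.~Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[BK]{BK} A.~Braverman, D.~Kazhdan, \emph{Remarks on the asymptotic Hecke algebra}, in Lie groups, geometry, and representation theory, Progr. Math. 326, 2018.

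\bibitem[BW]{BW} A.~Borel, N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[C]{C} P.~Cui, \emph{Category decomposition of $\mathrm{Rep}_k(\mathrm{SL}_n(F))$}, arXiv preprint, 2021.

\bibitem[CMNN]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann, J.~Noel, \emph{Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. 22 (2020).

\bibitem[D1]{D1} J.-F.~Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. 140 (2000).

\bibitem[D2]{D2} J.-F.~Dat, \emph{$\nu$-tempered representations of $p$-adic groups, I: $l$-adic case}, Duke Math. J. 126 (2005).

\bibitem[D3]{D3} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[D4]{D4} J.-F.~Dat, \emph{Un cas simple de correspondance de Jacquet--Langlands modulo $\ell$}, with an appendix by M.-F.~Vign\'eras, Proc. London Math. Soc. 104 (2012).

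\bibitem[D5]{D5} J.-F.~Dat, \emph{Simple subquotients of big parabolically induced representations of $p$-adic groups}, J. Algebra 510 (2018).

\bibitem[De]{De} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569, 1977.

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk, G.~Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Dr]{Dr} J.~Droschl, \emph{Lifting banal representations of classical groups}, arXiv:2604.07516.

\bibitem[He]{He} D.~Helm, \emph{The Bernstein center of the category of smooth $W(k)[\mathrm{GL}_n(F)]$-modules}, Forum Math. Sigma 4 (2016).

\bibitem[MeSo]{MeSo} R.~Meyer, M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[MS]{MS} A.~M\'inguez, V.~S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $\mathrm{GL}_m(D)$}, Duke Math. J. 163 (2014).

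\bibitem[Ne]{Ne} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[OS]{OS} E.~Opdam, M.~Solleveld, \emph{Extensions of tempered representations}, Geom. Funct. Anal. 23 (2013).

\bibitem[Q]{Q} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Linear representations of finite groups}, Grad. Texts in Math. 42, Springer, 1977.

\bibitem[Si]{Si} A.~Silberger, \emph{The Knapp--Stein dimension theorem for $p$-adic groups}, Proc. Amer. Math. Soc. 68 (1978); correction, ibid. 76 (1979).

\bibitem[SS]{SS} P.~Schneider, U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

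\bibitem[Su]{Su} K.~Suzuki, \emph{Trace Paley--Wiener theorem for Braverman--Kazhdan's asymptotic Hecke algebra}, arXiv:2407.02752.

\bibitem[T1]{T1} R.~Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[T2]{T2} R.~Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).

\bibitem[Ts]{Ts} C.-C.~Tsai, \emph{Local characters of mod-$\ell$ representations of a $p$-adic reductive group}, arXiv:2510.20509.

\bibitem[TT]{TT} R.~Thomason, T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, in The Grothendieck Festschrift III, Progr. Math. 88, 1990.

\bibitem[V1]{V1} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, 1996.

\bibitem[V2]{V2} M.-F.~Vign\'eras, \emph{Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).

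\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\end{thebibliography}

\end{document}
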